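\documentclass[11pt]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\wt}{\widetilde}

\title{Knot commensurability and the Reid--Walsh conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Reid and Walsh conjectured that a commensurability class contains at most three hyperbolic knot complements. Boileau, Boyer, Cebanu and Walsh proved this for knots without hidden symmetries. We show that in general there is no bound: infinitely many commensurability classes contain infinitely many hyperbolic knot complements. In each of our classes the number of knot complements of volume at most $v$ grows at least exponentially with $v$. We also obtain infinitely many hyperbolic knots of bounded volume which have hidden symmetries.
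\end{abstract}

\section{Introduction}

Manifolds and orbifolds in this paper are oriented, and knot complements are taken in $S^3$. Two $3$-orbifolds are \emph{commensurable} when some orbifold covers both with finite degree. Our subject is the number of hyperbolic knot complements in a commensurability class. We count them up to homeomorphism, so our lower bounds hold whether or not a knot is distinguished from its mirror image.

By a theorem of Reid \cite{Re}, the only knot with arithmetic complement is the figure-eight. The commensurability class of any other hyperbolic knot complement has a minimal orbifold, by Margulis' theorem. Following \cite{BBCW}, the class is called \emph{rigid} if the cusp cross-section of this orbifold is a Euclidean turnover, and \emph{flexible} otherwise. Neumann and Reid \cite[Proposition 9.1]{NR} showed that the class is rigid exactly when the knot has a \emph{hidden symmetry}, that is, an isometry between finite covers of its complement which does not descend to the complement.

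\begin{conjecture}[Reid--Walsh \cite{RW}]\label{conj:RW}
No commensurability class contains more than three hyperbolic knot complements.
\end{conjecture}

Boileau, Boyer, Cebanu and Walsh \cite[Theorem 1.2]{BBCW} proved the conjecture for flexible classes, and Hoffman \cite{Ho1} showed that their bound is attained infinitely often. Later work has excluded hidden symmetries for large families of knots \cite{HMW, CDM} and restricted the rigid classes which can contain a knot complement \cite{Ho2, Ho3}. For thirty years the only known rigid class containing one was that of the two dodecahedral knots \cite{AR}. Recently DeBlois, Gharagozlou and Hoffman \cite{DGH} found two more by a computer search among covers of prism orbifolds. In each they exhibit two knot complements, or four if mirror images are counted separately. It has remained unknown whether a commensurability class can contain infinitely many hyperbolic knot complements. See \cite[\S 4]{Wa} and \cite[Question 8.4]{DGH}.

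Our main result answers this question and disproves Conjecture \ref{conj:RW}.

\begin{theorem}\label{thm:main}
There are infinitely many commensurability classes each of which contains infinitely many hyperbolic knot complements.
\end{theorem}

It is a consequence of the following more precise statement.

\begin{theorem}\label{thm:covers}
There is a sequence of pairwise incommensurable hyperbolic $3$-orbifolds $\cO_k$ with the following properties.\\
$(1)$ Each $\cO_k$ has a single cusp, with cross-section $S^2(3,3,3)$, and the volumes of the $\cO_k$ are bounded.\\
$(2)$ For every $k$ and every odd $n\geq 1$, some knot complement covers $\cO_k$ with degree $12n$.\\
$(3)$ For every $k$ there is an $\epsilon_k>0$ such that, for all odd $n$, at least $\epsilon_k 3^{n/2}/n$ pairwise non-homeomorphic knot complements cover $\cO_k$ with degree $12n$.
\end{theorem}

Part (3) shows that arbitrarily many commensurable knots can have the same volume. In a flexible class no two do \cite[Theorem 1.7]{BBCW}. Taking $n=1$ answers \cite[Question 8.1]{DGH} and disproves a conjecture of Chesebro, DeBlois and Mondal \cite[Conjecture 0.1]{CDM}:

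\begin{corollary}
There are infinitely many hyperbolic knots of bounded volume which have hidden symmetries. \qed
\end{corollary}

Since commensurable groups are quasi-isometric, the bound of \cite[Corollary 1.10]{BBCW} also fails in the presence of hidden symmetries:

\begin{corollary}
Some quasi-isometry class contains infinitely many pairwise non-isomorphic groups of hyperbolic knots. \qed
\end{corollary}

The construction starts from the twelve-fold cover of a Bianchi orbifold by the figure-eight knot complement. This orbifold contains a simple closed curve two of whose lifts bound discs in $S^3$. The discs cross the knot but miss the other lifts. By taking commutators we obtain curves \emph{all} of whose lifts bound such discs, and these let us alter the orbifold without altering the $3$-sphere above it. To raise the degree we pass to cyclic covers of $S^3$ branched over an unknot which links the figure-eight knot. These are only branched covers of the orbifold. The main step is a single surgery which removes the branching from all of them at once. A last modification makes the orbifold hyperbolic. No computer calculation is needed.

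Several of the tools are borrowed. Compressing a punctured torus along one of two dual curves is the contraction of a capped surface \cite{FQ}. The use of iterated commutators to obtain an operation which is trivial as soon as one of several curves bounds a disc is familiar from Brunnian links and claspers \cite{Ha}. Re-embedding an arc to obtain hyperbolicity without changing a filling is an idea from the work of Myers \cite{My} and Kawauchi \cite{Ka}.

Section \ref{sec:conventions} contains conventions and background. The initial curve is found in \S\ref{sec:eight}, and its commutators are studied in \S\ref{sec:capped}. The branched covers are built in \S\ref{sec:branched}, and their branching is removed in \S\ref{sec:removing}. Theorem \ref{thm:covers} is proved in \S\ref{sec:proof}.

\section{Sheets, surgery and excellent manifolds}\label{sec:conventions}

Fundamental groups and covers are taken in the orbifold sense. The \emph{regular part} of an orbifold is the complement of its singular set, and base points lie there. The \emph{sheets} of a cover are the points over the base point. The fundamental group acts on them on the right, so permutations are composed from left to right. We put $[u,v]=uvu^{-1}v^{-1}$. Covers may be disconnected, and $\wt Y$ denotes the full preimage of a set $Y$. A cover \emph{branched} along a link in the regular part is a cover of the complement of the link, completed in the usual way.

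The \emph{framing} of a link component is a longitude, and surgery is performed along it. We use two standard cancellations.

\begin{lemma}\label{lem:cancel}
Let $\mathcal L$ be a framed link in a closed $3$-manifold $M$, and let $L'$ be a component of $\mathcal L$.\\
$(1)$ Let $\Pi$ be a connected planar surface bounded by components of $\mathcal L\setminus L'$ and inducing their framings. Suppose that the interior of $\Pi$ meets $\mathcal L$ transversely in a single point, which lies on $L'$. Then deleting $L'$ and any one component of $\partial\Pi$ does not change the result of surgery.\\
$(2)$ Suppose that a $2$-sphere meets $\mathcal L$ transversely in a single point, which lies on $L'$. Then deleting $L'$, cutting $M$ along the sphere and capping off with two balls does not change the result of surgery.
\end{lemma}

\begin{proof}
In (1), slide the chosen component across $\Pi$ over the other components of $\partial \Pi$. It becomes a $0$-framed meridian of $L'$, and such a pair cancels. In (2), a regular neighbourhood of the union of the sphere and $L'$ is a punctured $S^1\times S^2$. Surgery on $L'$ replaces it by a ball, and so does cutting and capping.
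\end{proof}

A compact $3$-manifold with non-empty boundary, other than a ball, is \emph{excellent} if it is irreducible and boundary-irreducible and its properly embedded incompressible annuli and tori are boundary-parallel. Suppose that it has a boundary component of genus at least two. Then after its boundary tori are removed it is hyperbolic of finite volume with geodesic boundary \cite{Th2}, so its finite covers are excellent as well.

\begin{theorem}[Myers {\cite[Theorem 1.1]{My}}]\label{thm:myers}
Let $P$ be a compact connected orientable $3$-manifold with no spherical boundary component. Every non-empty compact properly embedded $1$-manifold in $P$ is homotopic, relative to its boundary, to one whose exterior is excellent.
\end{theorem}

We also need the orbifold form of the equivariant loop theorem.

\begin{theorem}[\cite{MY, TY}]\label{thm:loop}
Let $\cQ$ be a compact orientable $3$-orbifold which is finitely covered by a manifold, and let $S\subset\partial\cQ$ be a connected subsurface without cone points. If $\pi_1(S)\to\pi_1(\cQ)$ is not injective, then some non-contractible simple closed curve in $S$ bounds a properly embedded disc with at most one cone point.
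\end{theorem}

\section{The figure-eight knot complement}\label{sec:eight}

Let $\omega=e^{2\pi i/3}$ and $\Gamma=\PSL(2,\ZZ[\omega])$, and set
$$a=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad b=\begin{pmatrix}1&0\\-\omega&1\end{pmatrix},\qquad \iota=\begin{pmatrix}0&-\omega\\ \omega^2&0\end{pmatrix}.$$
Riley \cite{Ri} showed that $\Gamma_0=\langle a,b\rangle$ has index $12$ in $\Gamma$ and uniformizes the complement of the figure-eight knot $K_0$, with $a$ and $b$ as meridians. The element $\iota$ is an involution and $\iota a\iota=b$, so $\iota$ normalizes $\Gamma_0$.

The stabilizer $\Gamma_\infty$ of $\infty$ consists of the maps $z\mapsto\omega^jz+\lambda$ with $\lambda\in\ZZ[\omega]$. Truncating the cusps therefore gives a twelve-fold cover $E\to\cO$, where $E$ is the exterior of $K_0$ and $\partial\cO=S^2(3,3,3)$. Its set of sheets is $\cX=\Gamma_0\backslash\Gamma$. Let $G$ be the group of permutations of $\cX$ induced by $\Gamma$. The two sheets
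$$c=\Gamma_0,\qquad d=\Gamma_0\iota$$
are distinct and are fixed by $\Gamma_0$. Put $\ell=ab^{-1}$.

\begin{lemma}\label{lem:monodromy}
$(1)$ The element $a^4$ fixes every sheet.\\
$(2)$ Any two sheets are interchanged by an element of $G$.\\
$(3)$ If $s\notin\{c,d\}$, then $s,s\ell,\dots,s\ell^4$ are distinct, and the $G$-conjugates of the $3$-cycle $(s\ \ s\ell\ \ s\ell^2)$ generate $\Alt(\cX)$.
\end{lemma}

\begin{proof}
Since $\partial E$ is connected, the translations in any $\Gamma$-conjugate of $\Gamma_0$ form a subgroup of index $12/3=4$ in $\ZZ[\omega]$. This proves (1).

Reduction modulo $2$ maps $\Gamma$ onto $\PSL(2,\mathbb F_4)\cong\Alt(5)$. It sends $a$ and $b$ to involutions. It sends $\ell$, whose trace is $2+\omega$, to an element of order five. The image of $\Gamma_0$ is thus dihedral of order ten and has index six. It follows that $\cX$ is divided into six pairs which are permuted by $\Gamma$. One pair is $\{c,d\}$, and $\ell$ permutes the other five cyclically. This gives the first assertion of (3).

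We claim that $\Gamma_0$ is transitive on $\cX\setminus\{c,d\}$. If not, it has two orbits there, each meeting each of the five pairs once. The element $a^2$ preserves every pair and every orbit, so it fixes every sheet. Then all its conjugates lie in $\Gamma_0$, so $\Gamma_0$ contains the translations by $1$ and $2\omega$. These generate a subgroup of index two in $\ZZ[\omega]$, a contradiction.

Hence $G$ has exactly two orbits on ordered pairs of distinct sheets, according to whether or not the sheets form one of the six pairs. Reversing the order preserves each orbit, which proves (2). Moreover, any two sheets from different pairs lie in the support of a conjugate of the $3$-cycle in (3). A set of $3$-cycles whose supports form a connected hypergraph generates the alternating group, so (3) follows.
\end{proof}

Let $e$ be the geodesic from $0$ to $\infty$. Its translates are edges of the $\Gamma$-invariant tessellation of ${\bf H}^3$ by regular ideal tetrahedra, and those ending at $\infty$ are the vertical lines over $\ZZ[\omega]$. Its stabilizer $\Gamma_e$ is dihedral of order six, generated by $z\mapsto\omega z$ and $\iota$. Let $Z_0\subset\cO$ be a thin regular neighbourhood of the union of $\partial\cO$ and the image of $e$. Then
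$$\pi_1(Z_0)=\Gamma_\infty *_{\ZZ/3}\Gamma_e.$$
The frontier $\partial_+Z_0$ of $Z_0$ lifts to a surface in ${\bf H}^3$ made of pieces of horospheres and of tubes about the translates of $e$. Let $W_0\subset S^3$ be the union of $\wt Z_0\subset E$ and the tubular neighbourhood of $K_0$.

\begin{proposition}\label{prop:ell}
The element $\ell$ is represented by a simple closed curve in the regular part of $\partial_+Z_0$ whose lifts at the sheets $c$ and $d$ are closed and null-homotopic in $W_0$.
\end{proposition}

\begin{proof}
The axis of $\iota$ has endpoints $\pm e^{\pi i/6}$. It meets the tube about $e$ in two points, at arguments $\pi/6$ and $7\pi/6$. These are inequivalent under $\Gamma_e$, since the orbit of a point fixed by $\iota$ is its orbit under the rotation of order three.

Define an arc $\delta$ as follows. It starts at the first of these points and climbs the tube about $e$ at argument $\pi/6$. It then runs straight across the horosphere about $\infty$ to the tube about $a(e)$. It descends this tube at argument $7\pi/6$, measured around $a(e)$, and ends on the axis of $a\iota a^{-1}$.

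The horizontal part of $\delta$ is close to the edge $[0,1]$ of the triangular lattice $\ZZ[\omega]$, and $\Gamma_\infty$ permutes the edges of this lattice simply transitively. If an edge leaves a lattice point in the direction $\theta$, the corresponding translate of $\delta$ runs along the tube over that point at argument $\theta+\pi/6$. So the $\Gamma_\infty$-translates of $\delta$ are disjoint. The interior of $\delta$ lies in the union of the horosphere about $\infty$ and the open upper halves of the adjacent tubes, and every element of $\Gamma\setminus\Gamma_\infty$ moves this union off itself. Thus $\delta$ projects to an embedded arc in $\partial_+Z_0$ which joins two distinct cone points of order two and meets no other cone point.

The boundary of a neighbourhood of this arc is a simple closed curve. With a suitable orientation it represents
$$(a\iota a^{-1})\,\iota=a\,(\iota a\iota)^{-1}\in\pi_1(Z_0),$$
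whose image in $\Gamma$ is $\ell$. The loops $a$ and $\iota a\iota$ have closed lifts at $c$. Each of these lifts is freely homotopic in $\wt Z_0$ to a curve on $\partial E$. That curve is a meridian, since $a$ and $b$ are meridians. So both lifts are null-homotopic in $W_0$, which proves the assertion for $c$. Conjugation by $\iota$ inverts the displayed element, and this gives the assertion for $d$.
\end{proof}

From now on $\ell$ also denotes this curve.

\section{Capped curves}\label{sec:capped}

In this section $\cQ$ is obtained from $\cO$ by deleting a link or by surgery on a link, where the link lies in the regular part of $\cO\setminus Z_0$. We fix a cover of $\cQ$ by a disjoint union of manifolds, each of finite degree, and denote its set of sheets by $\Omega$. We assume that a solid torus has been attached to each torus lying over $\partial\cO$.

\begin{definition}
A \emph{body} is a suborbifold $Z\subset\cQ$ obtained from $Z_0$ by attaching thin $1$-handles in the regular part. Its frontier is denoted by $\partial_+Z$, and the union of $\wt Z$ with the attached solid tori by $W(Z)$.

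A \emph{curve on $Z$} is an oriented simple closed curve $u$ in the regular part of $\partial_+Z$, with a \emph{marked point} on it and a path, its \emph{tail}, from the base point of $\cQ$ to the marked point. It represents an element of $\pi_1(\cQ)$, and the tail labels the lifts of the marked point by sheets. We say that $u$ is \emph{capped at} $s\in\Omega$ if $su=s$ and the lift of $u$ through the marked point labelled $s$ is null-homotopic in $W(Z)$.
\end{definition}

A body is a regular neighbourhood of the union of $\partial\cO$ and a graph, so paths can be pushed off it. Any element of $\pi_1(\cQ)$ is represented by a curve after one $1$-handle has been added. By changing the tail of $u$ we can replace $u$ by any conjugate $t^{-1}ut$, and this conjugate is capped at $st$ whenever $u$ is capped at $s$.

We shall enlarge bodies repeatedly. Each enlargement takes place away from the curves not involved in it, so these remain disjoint curves on the new body and remain capped. When a curve is used more than once, it is understood that parallel copies are taken.

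Let $u$ and $v$ be disjoint curves on $Z$. We realize their commutator as follows. Push them slightly out of $Z$, along annuli, to curves $\hat u$ and $\hat v$. Starting at the marked point of $u$, push a finger of $\hat u$ and of its annulus along an arc outside $Z$. Choose this arc homotopic to the reversed tail of $u$ followed by the tail of $v$. Stop when $\hat u$ crosses $\hat v$ at one point $p$, next to the marked point of $v$. Let $T$ be a thin punctured torus with spine $\hat u\cup\hat v$, placed so that the two annuli meet it only along the spine and leave it on opposite sides.

Add to $Z$ a thin neighbourhood of $T$ and the annuli in which $T$ is properly embedded, and call the result $Z'$. The union of $Z$, the annuli and $T$ collapses to the union of $Z$ and an arc through $p$. So $Z'$ is a body with one more $1$-handle than $Z$. We mark $\partial T$ near $p$, in the corner between the outgoing directions of $\hat u$ and $\hat v$, and give it the tail of $v$, slightly extended. Suitably oriented, it represents $[u,v]$, and we denote this curve on $Z'$ by $[u,v]$.

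\begin{lemma}\label{lem:commutator}
$(1)$ If $u$ and $v$ both fix $s$ and one of them is capped at $s$, then $[u,v]$ is capped at $s$.\\
$(2)$ If $u$ and $v$ are not null-homotopic in $Z$, then $[u,v]$ has infinite order in $\pi_1(Z')$.
\end{lemma}

\begin{proof}
In (1), the lift of $[u,v]$ is homotopic in $W(Z')$ to the commutator of two loops, one of which is null-homotopic. In (2), we have $\pi_1(Z')=\pi_1(Z)*\langle t\rangle$, and the curve represents $[u,tvt^{-1}]$.
\end{proof}

The next lemma also controls the lifts at sheets which are moved.

\begin{lemma}\label{lem:discs}
Suppose that $u$ is capped at every sheet outside $U\subset\Omega$, and $v$ at every sheet outside $V\subset\Omega$. Put $R=U\cap V$, and suppose that $Ru\cap R=Rv\cap R=\emptyset$. Then:\\
$(1)$ $[u,v]$ acts as the product of the disjoint $3$-cycles $(ru^{-1}\ \ r\ \ rv^{-1})$, $r\in R$.\\
$(2)$ $\wt T$ compresses in $W(Z')$ to a union of disjoint properly embedded discs. In particular, $[u,v]$ is capped at every sheet which it fixes.\\
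$(3)$ The disc corresponding to $r\in R$ contains two arcs which meet only at the marked point $r$. One runs there from the marked point $ru^{-1}$ alongside a lift of $\hat u$. The other runs there from the marked point $rv^{-1}$ alongside a lift of $\hat v$.
\end{lemma}

\begin{proof}
View $T$ as a square with its corners cut off and opposite sides identified. The curve $\hat u$ is the horizontal midline, $\hat v$ is the vertical midline, and the marked point is in the upper right corner. Then $\wt T$ has one square for each sheet $s$. The square to its right is $su$ and the square above it is $sv$. Note that $U$ is invariant under $u$, and $V$ under $v$.

For $s\notin V$, compress along the vertical midline of the square $s$. For $s\in V\setminus U$, compress along its horizontal midline. Each compressing disc is the union of a lifted annulus and a disc in $W(Z)$. The latter discs can be chosen embedded and disjoint, by Dehn's lemma and an innermost circle argument. The lifted annuli used are disjoint because at most one midline is chosen in each square.

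If $s\notin U\cup V$, the square $s$ closes up to a punctured torus, and compression turns it into a disc. If $s\in U\setminus V$, the top of the square is glued to its bottom, and compression leaves two discs, a left half and a right half. In the same way a square in $V\setminus U$ leaves a top half and a bottom half. The squares in $R$ are unchanged, and by hypothesis none of them has a neighbour in $R$.

So each remaining component of the compressed surface consists either of two halves glued along an arc, or of a square $r\in R$ with a half glued to each of its four sides. All of these are discs. A component of the first kind contains one marked point. A component of the second kind contains three, namely $ru^{-1}$, $r$ and $rv^{-1}$. Since $r[u,v]=rv^{-1}$, this proves (1) and (2). For (3), join these three corners by a horizontal and a vertical arc across the square $r$.
\end{proof}

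We call the arcs in (3) the \emph{$u$-arc} and the \emph{$v$-arc} of the disc. If several commutators are formed at the same time from disjoint curves on one body, the proof makes all of the resulting discs disjoint.

\section{A family of branched covers}\label{sec:branched}

\begin{lemma}\label{lem:axis}
There is a knot $\bar A$ in the regular part of $\cO\setminus Z_0$ whose preimage in $E$ has twelve components. One of these, $A$, is unknotted in $S^3$, has linking number $\pm8$ with $K_0$, and has linking number zero with each of the other eleven.
\end{lemma}

\begin{proof}
Choose a knot $A'$ in $E\setminus\wt Z_0$ which is freely homotopic to $a^4$. Since $W_0$ is a neighbourhood of a graph, crossing changes outside $W_0$ make $A'$ unknotted in $S^3$. After a small perturbation $A'$ projects homeomorphically to a knot in the regular part of $\cO$. Let $A$ be a $(2,1)$-cable of $A'$ lying close to it, and let $\bar A$ be the image of $A$. By Lemma \ref{lem:monodromy}(1), the preimage of $\bar A$ has twelve components $A_s$, which we label by the sheets over a point of $\bar A$. Say $A=A_r$. This component is unknotted, links $K_0$ exactly $\pm8$ times, and has even linking number with every other $A_s$.

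Given $s\neq r$, Lemma \ref{lem:monodromy}(2) provides a loop which interchanges $r$ and $s$. Perturb it to an arc from $\bar A$ to itself in the regular part of $\cO\setminus Z_0$, and change a crossing of $\bar A$ by a finger move along this arc. Exactly two lifts of the arc have an end on $A$, and both have their other end on $A_s$. So the linking number of $A$ with $A_s$ changes by $\pm 2$, with the sign at our disposal. The knot type of $A$ and its other linking numbers are unchanged. Finitely many such moves complete the proof.
\end{proof}

Identify a tubular neighbourhood of $\bar A$ with $D^2\times S^1$ so that the product longitude lifts to the preferred longitude of $A$. Let $\cO^\circ$ be the exterior of $\bar A$, with base point on $\partial D^2\times\{1\}$. A tail for $\ell$ in $\cO^\circ$ identifies the sheets of $E$ over this point with $\cX$. As $G$ is transitive, we can choose the tail so that the sheet $s_1$ adjacent to $A$ is neither $c$ nor $d$. Put
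$$s_0=s_1\ell^{-1},\qquad s_2=s_1\ell,\qquad s_3=s_1\ell^2.$$

Linking number with $A$ defines an infinite cyclic cover of the preimage of $\cO^\circ$ in $E$. As a cover of $\cO^\circ$ it has sheets $\cX\times\ZZ$, and each loop acts by a map of the form
$$(s,i)\mapsto(sg,\,i+f(s)),\qquad g\in G,\quad f:\cX\to\ZZ.$$
Since $s_0,\dots,s_3$ are distinct, we can choose the origin in each copy of $\ZZ$ so that $(s_h,i)\ell=(s_{h+1},i)$ for $h=0,1,2$. By Lemma \ref{lem:axis}, the product longitude of $\bar A$ acts trivially. The meridian $m$, suitably oriented, sends $(s_1,i)$ to $(s_1,i+1)$ and fixes the other sheets. Multiplying a loop by conjugates of $m^{\pm1}$ changes $f$ arbitrarily. So for each $g\in G$ some loop acts by $(s,i)\mapsto(sg,i)$.

Let $n\geq1$ be odd. Reduction modulo $n$ gives a connected cover of $\cO^\circ$ with sheets $\cX\times\ZZ/n$. Since $n$ is prime to $8$, a single torus lies over $\partial\cO$. We attach to it the $n$-fold cover of the tubular neighbourhood of $K_0$. We now extend the cover over $D^2\times S^1$ in two steps.

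\subsection{Splitting the branch curve}

Consider the $3$-cycles $(2h-1\ \ 2h\ \ 2h+1)$ for $1\leq h\leq(n-1)/2$. Let $\sigma_1$ be the product of those with $h$ odd, and $\sigma_2$ the product of those with $h$ even. The $n$-fold cover of a disc with two branch points and monodromies $\sigma_1,\sigma_2$ is connected and has Euler characteristic one. So it is a disc, and $\sigma_1\sigma_2$ is an $n$-cycle. Relabel the $n$ symbols by $\ZZ/n$ so that this cycle is $i\mapsto i+1$.

Fix two points $p_1,p_2$ in the interior of $D^2$ and standard loops $m_1,m_2$ around them with $m_1m_2=m$. Let $m_j$ act by $\sigma_j$ on $\{s_1\}\times\ZZ/n$ and trivially on the other sheets. This extends our cover to a cover of $\cO$ branched along $\{p_1,p_2\}\times S^1$. The part lying over the neighbourhood of $A$ is a solid torus whose meridian covers $m$. So the branched cover, together with the solid torus attached over $K_0$, is homeomorphic to the $n$-fold cyclic cover of $S^3$ branched along the unknot $A$. It is therefore $S^3$.

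\subsection{Adding local knots}

Let $J$ be the $(2,5)$ torus knot. It is a two-bridge knot with group
$$\langle x,y: xyxyx=yxyxy\rangle,$$
where $x$ and $y$ are meridians of the two bridges. The permutations $x=(1\,2\,3)$ and $y=(3\,4\,5)$ satisfy the relation, because $(xy)^2=(1\,4\,3\,2\,5)$ conjugates $y$ to $x$. The corresponding five-fold branched cover is $S^3$. Indeed, the bridge sphere lifts to a Heegaard surface of Euler characteristic $10-4\cdot2=2$. A longitude of $J$ acts by an even permutation which commutes with $x$, hence by a power of $x$.

For $j=1,2$, let $B_j$ be a small ball about $(p_j,1)$. Let $L_j$ be obtained from $\{p_j\}\times S^1$ by tying a copy of $J$ inside $B_j$, with $x$ corresponding to $m_j$. The element $y$ is represented by a small meridian $z_j$ of $L_j$ in the interior of $B_j$. Its tail follows that of $m_j$ to $\partial B_j$ and then stays inside $B_j$.

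Choose a set $I_j\subset\ZZ/n$ consisting of one element from each $3$-cycle of $\sigma_j$. Let $z_j$ act as the product of the $3$-cycles
$$\big((s_1,i)\ \ (s_2,i)\ \ (s_3,i)\big),\qquad i\in I_j.$$
Each non-trivial orbit of $\langle m_j,z_j\rangle$ has five elements, and $m_j,z_j$ act on it as $x,y$ do above. So we obtain a cover of $\cO$ branched along $L_1\cup L_2$ which agrees with the previous one outside $B_1\cup B_2$. We call it \emph{admissible}, and denote by $M$ its union with the solid torus over $K_0$. There are $3^{(n-1)/2}$ choices of $(I_1,I_2)$. The link $L_1\cup L_2$ depends neither on these choices nor on $n$.

It will be convenient to treat all admissible covers, of all degrees, as a single disconnected cover. Let $I$ be the disjoint union of their index sets $\ZZ/n$, and let $I_j\subset I$ now denote the union of the chosen subsets. The set of sheets is $\Omega=\cX\times I$.

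\begin{proposition}\label{prop:admissible}
$(1)$ The curve $\ell$ is capped at every sheet of $\{c,d\}\times I$. It maps $\{s\}\times I$ to $\{s\ell\}\times I$, and $(s_h,i)\ell=(s_{h+1},i)$ for $h=0,1,2$. Both $\ell$ and its tail miss $B_1\cup B_2$.\\
$(2)$ For each $g\in G$, some loop acts on $\Omega$ by $(s,i)\mapsto(sg,i)$.\\
$(3)$ Each $L_j$ has a framing which acts trivially on $\Omega$.\\
$(4)$ For $i\in I_j$, the sheets $(s_2,i)$ and $(s_3,i)$ determine two spheres, each mapped homeomorphically to $\partial B_j$. Cutting any of the manifolds $M$ along all such spheres in it, and capping off with balls, gives $S^3$.
\end{proposition}

\begin{proof}
The manifold $W(Z_0)$ is an unbranched cover of $W_0$, so the first assertion of (1) follows from Proposition \ref{prop:ell}. The rest of (1), and (2), were arranged in the infinite cyclic cover. The product longitude acts trivially, and a longitude of $J$ acts as a fixed power of $m_j$. Changing the framing by the opposite power gives (3). Finally, $M$ is obtained from $S^3$ as follows: for each five-element orbit, remove three balls lying over $B_j$ and glue in a copy of $S^3$ minus three balls. The spheres in (4) are two of the three gluing spheres.
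\end{proof}

\section{Removing the branch locus}\label{sec:removing}

We apply \S\ref{sec:capped} to $\cQ=\cO\setminus(L_1\cup L_2)$ and the union of the admissible covers. Marked points and feet of $1$-handles are always placed outside $B_1\cup B_2$, so that bodies meet these balls in thin tubes. A path can then be pushed off a body without changing the number of times it crosses $\partial B_1$ or $\partial B_2$.

Fix $j$. A loop or curve has \emph{type} $\sigma\in\Alt(\cX)$ if it sends $(s,i)$ to $(s\sigma,i)$ for $i\in I_j$ and fixes all other sheets. The loop $z_j$ has type $(s_1\,s_2\,s_3)$. By Proposition \ref{prop:admissible}(2) and Lemma \ref{lem:monodromy}(3), there are loops of every type in $\Alt(\cX)$.

\begin{lemma}\label{lem:threecycles}
For every $3$-cycle $\sigma$ on $\cX$ there is a curve of type $\sigma$ which is capped at every sheet that it fixes.
\end{lemma}

\begin{proof}
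Represent $z_j$ by a curve on a body and put $u_0=[\ell,z_j]$. By Proposition \ref{prop:admissible}(1), $u_0$ has the non-trivial type $(s_0\,s_1\,s_2)(s_1\,s_2\,s_3)^{-1}$. By Lemma \ref{lem:commutator}, it is capped on $\{c\}\times I$.

Fix a five-element set $Y\subset\cX$. The complement of $Y\times I_j$ in $\Omega$ is the union of the finitely many sets
$$\{s\}\times I_j\quad(s\notin Y),\qquad\qquad\{s\}\times(I\setminus I_j)\quad(s\in\cX).$$
For each of these sets, some conjugate of $u_0$ is capped on it and has non-trivial type in $\Alt(Y)$. For a set of the first kind, conjugate by a loop whose type sends $c$ to $s$ and sends $s_0,\dots,s_3$ into $Y$. For a set of the second kind, first conjugate by a loop from Proposition \ref{prop:admissible}(2) with $cg=s$. Then conjugate by a loop whose type sends $s_0g,\dots,s_3g$ into $Y$. In both cases, further conjugation by loops with type in $\Alt(Y)$ preserves the stated properties.

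Form an iterated commutator of these curves, adding one at a time. Since $\Alt(Y)$ is simple and non-abelian, each new curve can be conjugated so that its type does not commute with the type already obtained. All the curves fix every sheet outside $Y\times I_j$. So by Lemma \ref{lem:commutator} we end with a curve $h$, of non-trivial type in $\Alt(Y)$, which is capped at every sheet outside $Y\times I_j$.

Choose $r\in Y$ which is moved by the type of $h$. As $\cX$ has twelve elements, there is a $\tau\in\Alt(\cX)$ with $r\tau=r$ and $Y\tau\cap Y=\{r\}$. Let $h'$ be the conjugate of $h$ by a loop of type $\tau$. Apply Lemma \ref{lem:discs} with $U=Y\times I_j$ and $V=Y\tau\times I_j$. It shows that the type of $[h,h']$ is a $3$-cycle, and that $[h,h']$ is capped at every sheet it fixes. All $3$-cycles are conjugate in $\Alt(\cX)$, so the lemma follows.
\end{proof}

The curves just constructed pass through $B_j$ many times. We need a curve whose discs have spines avoiding the spheres of Proposition \ref{prop:admissible}(4). Two further commutators provide one.

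\begin{lemma}\label{lem:spines}
There are a body $Z$ and disjoint properly embedded punctured tori $T_1,T_2\subset Z$ with the following properties.\\
$(1)$ The curve $g_j=\partial T_j$ acts on $\Omega$ as $z_j$ does, and its tail misses $B_1\cup B_2$.\\
$(2)$ $\wt T_1\cup\wt T_2$ compresses in $W(Z)$ to a union of disjoint discs.\\
$(3)$ Each of these discs which has three marked points contains a tree joining them. The union of the trees can be moved off $\wt B_1\cup\wt B_2$ by an isotopy of $W(Z)$ which fixes its boundary.
\end{lemma}

\begin{proof}
We perform each step for $j=1,2$ at the same time. Let $t$ and $t'$ be curves given by Lemma \ref{lem:threecycles}, of types $(c\ s_2\ d)$ and $(d\ s_3\ c)$. Since $\ell$ is capped on $\{c,d\}\times I$, Lemma \ref{lem:discs} applies to $[t,\ell]$ with $R=\{s_2\}\times I_j$, and to $[t',\ell]$ with $R=\{s_3\}\times I_j$. Let $Z_1$ be the resulting body. Let $u$ be $[t,\ell]$ with its orientation reversed, and put $v=[t',\ell]$. Then
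$$u\ \hbox{ has type }\ (c\ s_1\ s_2),\qquad v\ \hbox{ has type }\ (d\ s_3\ s_2),$$
and the components of their preimages bound disjoint discs in $W(Z_1)$. For $i\in I_j$, the $\ell$-arc in the corresponding disc for $u$ joins the marked points $(s_1,i)$ and $(s_2,i)$. The $\ell$-arc in the disc for $v$ joins $(s_2,i)$ and $(s_3,i)$. These arcs run alongside lifts of $\ell$, so they miss $\wt B_1\cup\wt B_2$.

Both $u$ and $v$ have the tail of $\ell$. We can therefore form $g_j=[u,v]$ using a finger which misses $B_1\cup B_2$. Let $T_j$ be its punctured torus and $Z$ the resulting body. Lemma \ref{lem:discs} applies with $R=\{s_2\}\times I_j$ and shows that $g_j$ has type $(s_1\,s_2\,s_3)$. This gives (1) and (2).

For the tree indexed by $i\in I_j$, take the union of the $u$-arc and the $v$-arc. The two end segments of the $u$-arc follow lifts of the finger and so miss $\wt B_1\cup\wt B_2$. The rest of it is parallel, across a thin rectangle, to the arc of $\wt u$ from $(s_1,i)$ to $(s_2,i)$. This arc and the $\ell$-arc with the same ends cobound a subdisc of the disc for $u$. Move the $u$-arc across the rectangle and the subdisc, onto the $\ell$-arc. In the same way, move the $v$-arc onto the $\ell$-arc between $(s_3,i)$ and $(s_2,i)$. The trees originally lie outside $W(Z_1)$, the discs for $u$ and $v$ are disjoint, and each of these discs is used at most once. So the moves have disjoint supports, and together they give the isotopy in (3).
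\end{proof}

\begin{proposition}\label{prop:unbranched}
There is an orbifold $\cO'$, obtained by surgery on a link $L_1\cup L_2\cup\gamma_1\cup\gamma_2$ in the regular part of $\cO\setminus Z_0$, with the following property. The restriction of any admissible cover to the exterior of this link extends to an unbranched cover $E'\to\cO'$, and the union of $E'$ with the solid torus over $K_0$ is $S^3$.
\end{proposition}

\begin{proof}
Let $\Delta_j\subset B_j$ be a small meridian disc of $L_j$ bounded by $z_j$ and disjoint from the body $Z$ of Lemma \ref{lem:spines}. Join $\Delta_j$ to the marked point of $g_j$ by a band outside $Z$. The band follows the tail of $z_j$ backwards and then the tail of $g_j$, so it crosses $\partial B_j$ once and misses the other ball. Let $S_j$ be the union of $\Delta_j$, the band and $T_j$. We may assume that $S_1$ and $S_2$ are embedded and disjoint. After adding a half twist to the band if necessary, $\gamma_j=\partial S_j$ represents $z_jg_j^{-1}$.

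Frame $\gamma_j$ by $S_j$, and frame $L_j$ as in Proposition \ref{prop:admissible}(3). Let $\cO'$ be the result of surgery. All four framings act trivially on $\Omega$. So each admissible cover extends without branching over the surgery solid tori, giving a manifold $E'$. The union of $E'$ with the solid torus over $K_0$ is obtained from $M$ by surgery on the framed link $\wt L_1\cup\wt L_2\cup\wt\gamma_1\cup\wt\gamma_2$. We show that this surgery yields $S^3$.

Compress $\wt S_1\cup\wt S_2$ in $M$ as in Lemma \ref{lem:spines}(2). The result has one component $\Pi$ for each cycle of $z_1$ and one for each cycle of $z_2$, including the cycles of length one. It consists of a disc lying over $\Delta_j$ and a disc coming from $\wt T_j$, joined by one or three bands. Since $\gamma_j$ acts trivially, $\Pi$ has as many boundary components as bands. Hence $\Pi$ is a disc or a pair of pants. It meets $\wt L_1\cup\wt L_2$ in a single point. The framing of $L_j$ acts trivially, so the components of $\wt L_j$ also correspond to the cycles of $z_j$, and each meets exactly one $\Pi$.

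By Lemma \ref{lem:cancel}(1), we may delete $\wt L_1\cup\wt L_2$ together with one boundary component of each $\Pi$. What remains consists of two boundary components of each pair of pants. The pair of pants indexed by $i\in I_j$ has its bands at the sheets $(s_1,i)$, $(s_2,i)$ and $(s_3,i)$, and each of its boundary components runs along two of them. We choose to delete the component which runs along the bands at $(s_2,i)$ and $(s_3,i)$.

Each pair of pants has a spine formed by the cores of its bands, three radii of its disc over $\Delta_j$, and the tree of Lemma \ref{lem:spines}(3). Shrink the pairs of pants into thin neighbourhoods of their spines, and apply the isotopy of that lemma. They now meet the preimage of $\partial B_1\cup\partial B_2$ only where their bands cross it. So the sphere of Proposition \ref{prop:admissible}(4) at $(s_2,i)$ meets the remaining link in exactly one point, which lies on one of the two components indexed by $j$ and $i$. The sphere at $(s_3,i)$ meets the link in exactly one point, which lies on the other. Thus the spheres and the components of the link are geometrically dual. By Lemma \ref{lem:cancel}(2), surgery gives the manifold obtained from $M$ by cutting along these spheres and capping off, and this is $S^3$.
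\end{proof}

\section{Proof of Theorem \ref{thm:covers}}\label{sec:proof}

The orbifold $\cO'$ is covered by knot exteriors of every degree $12n$ with $n$ odd, but it need not be hyperbolic. We now apply \S\ref{sec:capped} to $\cQ=\cO'$ and the union of the covers $E'$, starting again from the body $Z_0$. The sheets are still $\cX\times I$, the curve $\ell$ is still capped on $\{c\}\times I$, and Proposition \ref{prop:admissible}(2) still holds.

\begin{lemma}\label{lem:everywhere}
There are a body $Z\subset\cO'$ and a curve $u$ on $Z$ which is capped at every sheet and has infinite order in $\pi_1(Z)$.
\end{lemma}

\begin{proof}
Let $z$ be a curve which runs once over a new $1$-handle and is null-homotopic in $\cO'$. Then $[\ell,z]$ fixes every sheet and is capped on $\{c\}\times I$. For each $s\in\cX$, some conjugate of it is capped on $\{s\}\times I$. Let $u$ be an iterated commutator of these twelve conjugates, and apply Lemma \ref{lem:commutator}.
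\end{proof}

Enlarge $Z$, away from $u$, to a connected suborbifold $Z^+$ by adding a regular neighbourhood of the singular set and, if necessary, of some arcs. Its frontier $\Sigma$ is a closed surface without cone points. In each $E'$, the preimage of $Z^+$ is a connected regular neighbourhood of the union of $\partial E'$ and a graph. So it is obtained from $\partial E'\times[0,1]$ by adding $1$-handles. The preimage of $Z$ corresponds to a subgraph and is $\pi_1$-injective in it. Hence $u\subset\Sigma$ has infinite order in $\pi_1(Z^+)$.

\begin{lemma}\label{lem:pattern}
There is a system $\Lambda$ of disjoint simple closed curves on $\Sigma$, containing $u$, such that every component of $\Lambda$ and of $\Sigma\setminus\Lambda$ is $\pi_1$-injective in $Z^+$.
\end{lemma}

\begin{proof}
Choose $\Lambda$ to be maximal among systems which contain $u$ and consist of disjoint, pairwise non-parallel curves of infinite order in $\pi_1(Z^+)$. Let $S$ be a complementary piece. Two curves on $\Sigma$ which cross once cannot both vanish in the rational homology of the underlying manifold of $Z^+$. By maximality, $S$ is therefore planar.

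Suppose that $S$ is not $\pi_1$-injective, and let $D$ be a disc given by Theorem \ref{thm:loop}. Choose components $\lambda_1,\lambda_2$ of $\partial S$ on opposite sides of $\partial D$. Let $\lambda\subset S$ be their band sum along an arc which crosses $\partial D$ once. The disc $D$ splits $\pi_1(Z^+)$ over a finite group. In the associated tree $\lambda_1$ and $\lambda_2$ fix the two ends of an edge. Neither fixes any edge, since they have infinite order. So their product $\lambda$ has no fixed point. Thus $\lambda$ has infinite order, and it is parallel to no component of $\Lambda$ because these components miss $D$. This contradicts maximality.
\end{proof}

Let $N\subset\Sigma$ be a union of annuli around $\Lambda$, and let $F$ be the closure of $\Sigma\setminus N$. The closure $P$ of $\cO'\setminus Z^+$ is a connected manifold with boundary $\Sigma$. Choose a non-empty system of disjoint properly embedded arcs in $P$, with ends in $N$, whose union with $N$ is connected. By Theorem \ref{thm:myers} we may assume that their exterior is excellent. Let $H$ be a regular neighbourhood in $P$ of the union of $N$ and the arcs, with $H\cap\Sigma=N$. It is a handlebody of genus at least two, and $u$ is a non-separating curve on $\partial H$. The closure $P_0$ of $P\setminus H$ is excellent. Put
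$$X=Z^+\cup_F P_0,\qquad\hbox{so that}\qquad\cO'=X\cup H.$$

\begin{lemma}\label{lem:simple}
Let $\wt X$ be the preimage of $X$ in the cover $E'$ of degree $12$. Then $\wt X$ is irreducible and boundary-irreducible, and every incompressible torus in it is parallel to $\partial E'$.
\end{lemma}

\begin{proof}
The manifold $\wt Z^+$ is irreducible, and its incompressible tori are parallel to $\partial E'$. The surfaces $\partial E'$, $\wt F$ and $\wt N$ are incompressible in it, the last two by Lemma \ref{lem:pattern}. The components of $\wt P_0$ are excellent and have no boundary tori. No component of $\wt F$ is a disc, and every component of $\partial\wt P_0\setminus\wt F$ has negative Euler characteristic. So the curves of $\partial\wt F$ are essential in $\partial\wt P_0$, and $\wt F$ is incompressible on both sides. It follows that $\wt X$ is irreducible.

Suppose that $D$ is a compressing disc for $\partial\wt X$, chosen so that $\partial D$ meets $\partial\wt F$ minimally. We may assume that $D\cap\wt F$ contains no circles. If it contains an arc, then some component $D_0$ of $D\cap\wt P_0$ is a disc whose boundary crosses $\partial\wt F$. Since $\partial D_0$ bounds a disc in $\partial\wt P_0$, it forms a bigon there with $\partial\wt F$. If the bigon lies in $\partial\wt X$, we isotope $\partial D$ across it. If it lies in $\wt F$, we boundary-compress $D$ along an outermost arc of $D\cap\wt F$ in the bigon and keep an essential one of the two resulting discs. Both cases contradict minimality. So $D$ lies in $\wt Z^+$ or in $\wt P_0$, and the previous paragraph excludes both.

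Finally, let an incompressible torus meet $\wt F$ minimally. If it meets $\wt F$ at all, it meets $\wt P_0$ in incompressible annuli, and these are parallel to annuli in $\partial\wt P_0$. The latter annuli lie in $\wt F$, as they cannot contain a component of $\partial\wt P_0\setminus\wt F$. This contradicts minimality. So the torus lies in $\wt Z^+$ and is parallel to $\partial E'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:covers}]
Let $H^+$ be obtained from $H$ by attaching a $2$-handle along $u$. Then $H$ is the exterior in $H^+$ of the cocore $\alpha$ of this handle. Let $\kappa$ be an unknot in a ball in $H^+\setminus\alpha$. Apply Theorem \ref{thm:myers} in the exterior of $\kappa$. It gives an arc $\alpha_\infty$, homotopic to $\alpha$ relative to its ends, such that the exterior $H_\infty$ of $\alpha_\infty\cup\kappa$ in $H^+$ is excellent. Let $H_k$ be the $1/k$-Dehn filling of $H_\infty$ along $\kappa$. Twisting along a disc bounded by $\kappa$ identifies $H_k$ with the exterior in $H^+$ of an arc $\alpha_k$, which is again homotopic to $\alpha$ relative to its ends.

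Identify the non-toral boundary component of $H_\infty$ with $\partial H$ by extending the identity on their common part in $\partial H^+$ over the remaining annulus. Set
$$\cO_k=X\cup H_k,\qquad k=1,2,\dots,\infty.$$

\medskip\noindent\emph{The covers.} Consider one of the covers $E'\to\cO'$. Since $u$ fixes every sheet, the cover $\wt H\to H$ extends to a cover $\wt H^+\to H^+$. For $k<\infty$, restrict this to a cover $\wt H_k\to H_k$. The inclusions of $\partial H$ and $\partial H_k$ in $H^+$ are homotopic relative to their common part, so the two covers agree on the boundary. Replacing $\wt H$ by $\wt H_k$ in $E'$ therefore gives a connected manifold $E_k$ which covers $\cO_k$.

The curve $u$ is capped at every sheet. So in the $3$-sphere containing $E'$, its lifts bound disjoint discs in $W(Z)$. The union of $\wt H$ with neighbourhoods of these discs is a copy of $\wt H^+$. The union of $\wt H_k$ with the same neighbourhoods is also a copy of $\wt H^+$, with the same identification of the boundary. Hence the replacement does not change the closed manifold, and $E_k$ is the exterior of a knot in $S^3$. Thus every admissible cover of degree $12n$ gives a knot exterior covering $\cO_k$ with degree $12n$.

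\medskip\noindent\emph{Hyperbolicity.} Take $n=1$. The manifolds $E_k$ are Dehn fillings of the corresponding cover $E_\infty=\wt X\cup\wt H_\infty$ of $\cO_\infty$, along the slopes $1/k$ on the twelve lifts of $\kappa$. The components of $\wt H_\infty$ are excellent, and by Lemma \ref{lem:simple} the gluing surface is incompressible on both sides. So $E_\infty$ is irreducible. An incompressible torus can be isotoped off the gluing surface, because $\wt H_\infty$ has no essential annuli, and it is then boundary-parallel. Moreover $E_\infty$ is not Seifert fibred, since it has boundary and contains a closed incompressible surface of genus at least two. So $E_\infty$ is hyperbolic \cite{Th2}.

By the hyperbolic Dehn surgery theorem \cite{Th1}, $E_k$ is hyperbolic for large $k$. Its volume is less than that of $E_\infty$ and converges to it. For these $k$ the orbifold theorem \cite{BLP} shows that $\cO_k$, with its boundary $S^2(3,3,3)$ removed, is hyperbolic. So all the knots constructed over $\cO_k$ are hyperbolic. This proves (1) and (2) for large $k$.

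The commensurability class of $\cO_k$ contains knot complements of different volumes, so it is non-arithmetic by \cite{Re}. The volumes in a non-arithmetic class are integer multiples of the volume of its minimal orbifold. The volumes of the $\cO_k$ are bounded and take infinitely many values. After passing to a subsequence, the $\cO_k$ are therefore pairwise incommensurable.

\medskip\noindent\emph{Counting.} Fix $k$ and $n$. The $3^{(n-1)/2}$ choices of $(I_1,I_2)$ give actions of $\pi_1(\cO_k)$ on the same set $\cX\times\ZZ/n$. The loops in $\cO^\circ$, and the loops $z_1$ and $z_2$, can be perturbed off the surgery link and off $H$, so they define elements of $\pi_1(\cO_k)$ which act as before. The loops in $\cO^\circ$ act transitively, and in the same way for every choice. Hence an isomorphism between two of the actions which fixes a sheet is the identity. The action of $z_j$ determines $I_j$. It follows that the stabilizers of a given sheet are $3^{(n-1)/2}$ distinct subgroups of $\pi_1(\cO_k)$, each of which is a knot group.

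By Margulis' theorem, $\pi_1(\cO_k)$ has some finite index $N_k$ in its commensurator in the full isometry group of ${\bf H}^3$. By Mostow--Prasad rigidity, two of our subgroups give homeomorphic knot complements only if they are conjugate in this commensurator. Each has index $12nN_k$ there, and so has at most $12nN_k$ conjugates. We obtain at least $3^{(n-1)/2}/(12nN_k)$ pairwise non-homeomorphic knot complements, which proves (3).
\end{proof}

This completes the proof of Theorem \ref{thm:main} as well.

\begin{remark}
We do not know whether the number of knot complements of volume at most $v$ in a commensurability class is always bounded by an exponential function of $v$. Nor does the construction decide \cite[Conjecture 4.14]{BBCW}, which predicts that no two knot complements in a rigid class have a common finite cyclic cover. That conjecture is known for small knots \cite{Ho2}.
\end{remark}

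\end{document}
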